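# Superposition of calibrations and complete $G_2$ and Spin(7) manifolds of infinite topological type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct complete, simply connected Riemannian manifolds with holonomy $G_2$ and Spin(7) whose second Betti number is infinite. The construction also gives every finite second Betti number, and it applies to holonomy SU(3) as well. All these metrics have bounded curvature and quartic volume growth. We superpose Taub-NUT spaces along skew lines in $\mathbb R^4$ so that the calibration stays closed, and then apply a criterion of unobstructedness on complete manifolds.

## §0. Introduction

Let $Y$ be a complete, simply connected, irreducible Riemannian manifold which is Ricci-flat. Unless its holonomy group is the whole rotation group, it is one of $\mathrm{SU}(n)$, $\mathrm{Sp}(n)$, $G_2$ and $\mathrm{Spin}(7)$. When $Y$ is not compact, a basic question is whether its topology must be finite. Anderson, Kronheimer and LeBrun showed that it need not be for holonomy $\mathrm{Sp}(1)$ [1], and Goto gave hyperkähler examples in higher dimensions [12]. These examples rest on the Gibbons-Hawking ansatz [11] and on hyperkähler quotients. For $G_2$ and $\mathrm{Spin}(7)$ the question has, to our knowledge, remained open.

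The first complete metrics with these two holonomy groups are the asymptotically conical ones of Bryant and Salamon [4]. Metrics with a circle of finite length at infinity were found in [3], [6], and asymptotically cylindrical ones in [15], [16]. Foscolo, Haskins and Nordström obtained infinitely many diffeomorphism types with holonomy $G_2$ from circle bundles over Calabi-Yau threefolds [8] (see also [9]). Foscolo [7] and Cavalleri [5] did the same for $\mathrm{Spin}(7)$. Each of these manifolds has finite topological type, and its volume growth is either linear or of order at least six. We prove the following.

**Main theorem (theorems 6-1 and 7-1).** *Let $H$ be $\mathrm{SU}(3)$, $G_2$ or $\mathrm{Spin}(7)$, and let $b\in\{0,1,2,\dots,\infty\}$. There is a complete, simply connected Riemannian manifold $Y$, of dimension $6$, $7$ or $8$ respectively, such that:*

1. *the holonomy group of $Y$ is $H$;*
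2. *$H_2(Y,\mathbb Z)$ is free of rank $b$;*
3. *the curvature is bounded, and balls of radius $R\ge1$ have volume between $C^{-1}R^4$ and $CR^4$;*
4. *a torus of dimension $\dim Y-4$ acts effectively on $Y$, preserving the $H$ structure.*

Our method comes from Goto's deformation theory of calibrations [13]. There a geometric structure is a closed form $\Phi$ with values in an orbit of the general linear group, and it is deformed as $\rho_{\exp a(t)}\Phi$ for a power series $a(t)$. Every obstruction is an exact form. Hence all obstructions vanish once exact forms have primitives tangent to the orbit. For $\mathrm{Spin}(7)$ this holds because the tangent space contains all anti-self-dual 4-forms.

The theory of [13] concerns compact manifolds. However, an anti-self-dual primitive can be obtained from a given primitive by an orthogonal projection in $L^2$. This needs no Green operator and no finiteness of cohomology. It leads to the following criterion, in which $\|\cdot\|_{(p)}$ is the sum of the $L^p$ norm and the $C^{1,1/2}$ norm, and $e_+$ is the self-dual part of $e$.

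**Theorem 1-2 (criterion of unobstructedness).** *Let $\Phi$ be a $\mathrm{Spin}(7)$ structure of bounded geometry, and let $\Phi+e$ be a closed 4-form. If $\|e\|_{(4)}+\|e_+\|_{(2)}$ is sufficiently small, then there is a closed $\mathrm{Spin}(7)$ structure near $\Phi$.*

The combination of a global $L^2$ estimate with local elliptic estimates is due to Joyce, who used it on compact manifolds [14].

We apply the criterion to a $T^4$ fibration over $\mathbb R^4$ which degenerates along finitely or infinitely many lines. The underlying ansatz is the diagonal case of the toric ansatz of Madsen and Swann [18], [19]. Metrics of this shape also occur in the study of intersecting Kaluza-Klein monopoles [2]. The closest existence theorem known to us is Li's Taub-NUT type Calabi-Yau metric on $\mathbb C^3$ [17], which also starts from a superposition of harmonic functions on a four dimensional base. Two points are specific to our construction. The superposition can be made exactly closed and smooth by an explicit formula. Its distance from the orbit decays like $|x|^{-2}$, which just fails to be square integrable, and one correction on flat $\mathbb R^4$ repairs this.

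Section 1 fixes notation and states the criterion. Section 2 contains three analytic lemmas, and section 3 proves the criterion. In section 4 we construct the superposition and verify the hypothesis of the criterion. Section 5 determines the parallel vector fields. The holonomy groups are identified in sections 6 and 7.

## §1. Calibrations on complete manifolds

Let $V$ be a real vector space of dimension 8, and let $p_1,q_1,\dots,p_4,q_4$ be a basis of $V^*$. The Cayley form is
$$\Phi^0=\tfrac12\Big(\sum_j p_j\wedge q_j\Big)^2+\operatorname{Im}\big((p_1+iq_1)\wedge\dots\wedge(p_4+iq_4)\big).\tag{1-1}$$
As in [13], $\rho$ is the action of $\mathrm{GL}(V)$ on forms and $\hat\rho$ is its differential. A *$\mathrm{Spin}(7)$ structure* on an 8-manifold $X$ is a smooth 4-form $\Phi$ which lies in the orbit of $\Phi^0$ at each point. It need not be closed. We use the following standard facts (see [14, §10.5]).

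* **(S1)** $\Phi$ determines a metric $g$, for which the basis in (1-1) is orthonormal, and an orientation, for which $\Phi$ is self-dual.
* **(S2)** The map $a\mapsto\hat\rho_a\Phi$ is an isomorphism from the trace-free symmetric endomorphisms of $TX$ onto the anti-self-dual 4-forms.
* **(S3)** If $d\Phi=0$, then $\Phi$ is parallel and $g$ is Ricci-flat.
* **(S4)** In that case the restricted holonomy group is one of
$$\{1\},\quad \mathrm{SU}(2),\quad \mathrm{SU}(3),\quad G_2,\quad \mathrm{SU}(2)\times\mathrm{SU}(2)\subset\mathrm{Sp}(2)\subset\mathrm{SU}(4),\quad \mathrm{Spin}(7).$$
The first four groups have fixed subspaces of dimension $8,4,2,1$. The others fix no non-zero vector.

**Definition 1-1 (bounded geometry).** A $\mathrm{Spin}(7)$ structure $\Phi$ has *bounded geometry* if $g$ is complete, its injectivity radius is bounded below, and every covariant derivative of order $\ge0$ of the curvature and of $\Phi$ is bounded.

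For a tensor $w$ we put
$$\|w\|_{(p)}=\|w\|_{L^p}+\|w\|_{C^{1,1/2}}.$$
Then $\|w\|_{(4)}\le2\|w\|_{(2)}$. The self-dual and anti-self-dual parts of a 4-form $e$ are written $e_+$ and $e_-$.

**Theorem 1-2 (criterion of unobstructedness).** *Let $\Phi$ be a $\mathrm{Spin}(7)$ structure of bounded geometry. There are constants $\delta_0,C>0$, depending only on the bounds in definition 1-1, with the following property. Let $e$ be a 4-form such that*
$$d(\Phi+e)=0,\qquad \delta:=\|e\|_{(4)}+\|e_+\|_{(2)}\le\delta_0 .$$
*Then there is a smooth trace-free symmetric endomorphism $a$ with*
$$d\,\rho_{\exp a}\Phi=0,\qquad \|a\|_{(4)}\le C\delta .$$
*All covariant derivatives of $a$ are bounded, and $a$ is invariant under every diffeomorphism preserving $\Phi$ and $e$.*

## §2. Preliminary results

Our first lemma takes the place of the cohomological hypothesis of [13].

**Lemma 2-1.** *Let $\Phi$ have bounded geometry. There is a linear operator $S$, defined on 4-forms $w$ with $\|w\|_{(2)}<\infty$, such that $Sw$ is anti-self-dual and*
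$$d(Sw)=dw,\qquad \|Sw\|_{(2)}\le C\|w\|_{(2)} .$$
*It commutes with the automorphisms of $\Phi$.*

*Proof.* Let $v$ be the orthogonal projection of $w$ onto the $L^2$ closure of $d^*C_c^\infty(\wedge^5)$. Then $\|v\|_{L^2}\le\|w\|_{L^2}$, and in the sense of distributions
$$dv=dw,\qquad d^*v=0 .$$
Interior Schauder estimates for $d+d^*$, on balls of a fixed radius, give
$$\|v\|_{C^{1,1/2}}\le C\big(\|dw\|_{C^{0,1/2}}+\|v\|_{L^2}\big).$$
Since $*v$ is closed, $Sw=v-*v$ has the required properties. ∎

The other two lemmas concern Euclidean $\mathbb R^4$. For a line $\ell$ we put
$$u_\ell(x)=\big(1+\operatorname{dist}(x,\ell)\big)^{-1}.$$

**Lemma 2-2.** *Let $\ell,\ell',\ell''$ be lines parallel to coordinate axes, with $\ell$ and $\ell'$ not parallel to each other. If $2\lambda+\mu>4$ and $0\le3\mu\le2\lambda$, then*
$$\int_{\mathbb R^4}u_\ell^\lambda\,u_{\ell'}^\lambda\,u_{\ell''}^\mu\,dx\le C(\lambda,\mu),$$
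*whatever the positions of the lines.*

*Proof.* We may assume that $\ell$ is parallel to the $x_1$ axis, that $\ell'$ is parallel to the $x_2$ axis, and that $x_3$ is constant on $\ell''$. Put $s=(2\lambda+\mu)/4$, so that $s>1$ and $s\ge\mu$. If $x_i=c$ on a line, then its function $u$ is at most $(1+|x_i-c|)^{-1}$.

We distribute the exponents among the coordinates. The factor $u_\ell^\lambda$ gives $s$, $(s-\mu)/2$, $s/2$ to $x_2,x_3,x_4$. The factor $u_{\ell'}^\lambda$ gives the same exponents to $x_1,x_3,x_4$. The factor $u_{\ell''}^\mu$ gives $\mu$ to $x_3$. Every coordinate receives the total exponent $s$. By Hölder's inequality in each variable, the integral is at most $\big(\int_{\mathbb R}(1+|t|)^{-s}dt\big)^4$. ∎

Let $E^*$ be the exterior algebra on symbols $dx_1,\theta_1,\dots,dx_4,\theta_4$. We give it the metric $g_0$ and the orientation for which this is an oriented orthonormal basis. On functions $\mathbb R^4\to E^*$ we have the operator $d_0=\sum_j dx_j\wedge\partial_j$.

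**Lemma 2-3.** *Let $w:\mathbb R^4\to E^4$ be smooth, with $|\partial^kw|\le C_k\varepsilon$ for all $k\ge0$, where $\varepsilon\in L^3\cap L^\infty$. There is a smooth $\beta:\mathbb R^4\to E^3$ such that $w+d_0\beta$ is anti-self-dual for $g_0$ and*
$$\sup|\partial^k\beta|\le C_k'\big(\|\varepsilon\|_{L^3}+\|\varepsilon\|_{L^\infty}\big),\qquad \|\partial\beta\|_{L^4}\le C\|\varepsilon\|_{L^4}.\tag{2-1}$$
*Moreover, for every line $\ell$,*
$$\|u_\ell\,\partial\beta\|_{L^2}+\|u_\ell^2\,\beta\|_{L^2}\le C\|u_\ell^{1/4}\varepsilon\|_{L^2}.\tag{2-2}$$
*The constants depend only on the $C_k$.*

*Proof.* Suppose first that $w$ has compact support. Let $v$ be the Newtonian potential of the self-dual part of $w$, and put $\beta=-2d_0^*v$. Since $v$ is self-dual, $d_0^*d_0v=*\,d_0d_0^*v$. Hence the self-dual part of $d_0d_0^*v$ is $\frac12\Delta v$, and $w+d_0\beta$ is anti-self-dual.

We have $\beta=\mathcal K*w$, where the kernel $\mathcal K$ is homogeneous of degree $-3$ and smooth away from the origin. The map $w\mapsto\partial\beta$ is a Calderón-Zygmund operator. The kernel is integrable on the unit ball and lies in $L^{3/2}$ outside it. So the formula $\beta=\mathcal K*w$ makes sense for the given $w$, and it yields the first estimate of (2-1). By truncation, the anti-self-duality and the description of $\partial\beta$ remain valid. This gives the second estimate.

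The average of $u_\ell^{\pm1/2}$ over a ball with centre $x$ and radius $R$ is comparable to $(1+R+\operatorname{dist}(x,\ell))^{\mp1/2}$. Thus $u_\ell^{1/2}$ is a Muckenhoupt $A_2$ weight, with a constant independent of $\ell$. Calderón-Zygmund operators are bounded on $L^2$ with such a weight [20, Chapter V], so
$$\int|\partial\beta|^2u_\ell^{1/2}\le C\int\varepsilon^2u_\ell^{1/2}.\tag{2-3}$$
This bounds the first term of (2-2).

The function $\beta$ lies in $L^{12}$ by the Hardy-Littlewood-Sobolev inequality, and its gradient is bounded. Hence it tends to zero at infinity. Along a ray leaving $\ell$ orthogonally we therefore have
$$|\beta(r)|^2\le\int_r^\infty\frac{(1+s)^{1/2}}{s^2}\,ds\cdot\int_0^\infty\frac{|\partial\beta|^2}{(1+s)^{1/2}}\,s^2ds .$$
The first factor is at most $C(r^{-1}+r^{-1/2})$, which is integrable against $(1+r)^{-4}r^2dr$. Integrating over all such rays and using (2-3), we bound the second term of (2-2). ∎

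## §3. Proof of the criterion

### §3-1. The obstructions

We look for a series $a(t)=\sum_{k\ge1}a_kt^k$ of trace-free symmetric endomorphisms such that
$$d\,\rho_{\exp a(t)}\Phi=d(\Phi+te).\tag{3-1-1}$$
At $t=1$ the right hand side vanishes. For $k\ge1$, the coefficient of $t^k$ in $\rho_{\exp a(t)}\Phi$ is $\hat\rho_{a_k}\Phi+R_k$, where
$$R_k=\sum_{l\ge2}\frac1{l!}\sum_{k_1+\dots+k_l=k}\hat\rho_{a_{k_1}}\cdots\hat\rho_{a_{k_l}}\Phi$$
involves only $a_1,\dots,a_{k-1}$. Thus (3-1-1) is the system
$$d\hat\rho_{a_1}\Phi=de,\qquad d\hat\rho_{a_k}\Phi=-dR_k\quad(k\ge2).$$
The $k$th obstruction $dR_k$ is exact, and its primitive $R_k$ is at least quadratic in the earlier coefficients. By Hölder's inequality,
$$\|\hat\rho_{b_1}\cdots\hat\rho_{b_l}\Phi\|_{(2)}\le C^l\,\|b_1\|_{(4)}\cdots\|b_l\|_{(4)}\qquad(l\ge2).\tag{3-1-2}$$
So $R_k$ lies in the domain of $S$ whenever the earlier coefficients have finite norm $\|\cdot\|_{(4)}$. By (S2) and lemma 2-1 we can solve the system inductively by
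$$\hat\rho_{a_1}\Phi=e_-+Se_+,\qquad \hat\rho_{a_k}\Phi=-SR_k\quad(k\ge2).\tag{3-1-3}$$

### §3-2. Convergence

*Proof of theorem 1-2.* For a large constant $C$, let $y(s)=\sum_{k\ge1}y_ks^k$ be the solution of
$$y=Cs+C\big(\exp(Cy)-1-Cy\big),\qquad y(0)=0 .$$
It is holomorphic near $s=0$ by the implicit function theorem. From (3-1-2), (3-1-3) and induction on $k$ we obtain $\|a_k\|_{(4)}\le y_k\delta^k$. If $\delta_0$ is small, then $a=\sum_k a_k$ converges and $\|a\|_{(4)}\le y(\delta)\le2C\delta$. The convergence holds in $C^1$, so (3-1-1) gives $d\rho_{\exp a}\Phi=0$. Each step commutes with the diffeomorphisms preserving $\Phi$ and $e$.

It remains to prove regularity. In local coordinates the equation $d\rho_{\exp a}\Phi=0$ reads
$$\sum_iA^i(x,a)\,\partial_ia=B(x,a),$$
with $A^i$ and $B$ smooth. At $a=0$ its symbol is $b\mapsto\xi\wedge\hat\rho_b\Phi$. This is injective for $\xi\ne0$, because an anti-self-dual form $\eta$ with $\xi\wedge\eta=0$ also satisfies $i_\xi\eta=0$. The symbol stays injective for small $a$. Hence
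$$\sum_{i,j}\partial_j\big({}^tA^jA^i\,\partial_ia\big)=\sum_j\partial_j\big({}^tA^jB\big)$$
is a system in divergence form satisfying the Legendre-Hadamard condition. By the Schauder estimates for such systems [10, Chapter 5], a bound for $a$ in $C^{k,1/2}$ with $k\ge1$ gives a bound in $C^{k+1,1/2}$. These bounds are uniform on $X$ because $\Phi$ has bounded geometry. ∎

## §4. Superposition of Taub-NUT structures

### §4-1. The manifold

**Definition 4-1-1 (sparse configurations).** Let $D\ge8$. A finite or infinite sequence of lines $\ell_1,\ell_2,\dots$ in $\mathbb R^4$ is *$D$-sparse* if each line is parallel to a coordinate axis and
$$\operatorname{dist}(\ell_{n'},\ell_n)\ge2^nD\qquad(n'<n).$$

For any choice of axes, the lines $\ell_n$ through the points $2^{n+1}D\,(1,1,1,1)$ form such a sequence.

We fix a $D$-sparse configuration whose directions are exactly $\partial_1,\dots,\partial_m$, where $m\in\{2,3,4\}$. From now on, constants are independent of $D$ and of the configuration. Put $r_n=\operatorname{dist}(\cdot,\ell_n)$ and $u_n=(1+r_n)^{-1}$. The configuration is locally finite. If $\ell_{n_0}$ is a line nearest to $x$, the triangle inequality gives
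$$r_n(x)\ge2^{n-1}D\qquad(n\ne n_0).\tag{4-1-1}$$

Let $W$ be the complement of the lines. It is simply connected, and $H_2(W,\mathbb Z)$ is freely generated by small spheres linking the lines. For $j=1,\dots,4$ we define on $W$
$$h_j=\sum_{\ell_n\parallel\,\partial_j}\frac1{2r_n},\qquad F_j=-\,i_{\nabla h_j}\,i_{\partial_j}\,dx_{1234}.$$
The series converge by (4-1-1). The function $h_j$ is harmonic and independent of $x_j$, so $F_j$ is closed. Its period on a linking sphere is $\pm2\pi$ if the line is parallel to $\partial_j$, and zero otherwise.

Hence there is a principal bundle $X^0\to W$ with group $T=(\mathbb R/2\pi\mathbb Z)^4$, and a connection $(\theta_1,\dots,\theta_4)$ with $d\theta_j=F_j$. We write $K_j$ for the generators of the action.

For a single line $\ell$, say parallel to $\partial_1$, this is the Gibbons-Hawking ansatz [11]. The bundle is then a dense open subset of
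$$X_\ell=\mathrm{TN}\times\mathbb R\times T^3,$$
where $\mathrm{TN}$ is the Taub-NUT space. The hyperkähler forms of $\mathrm{TN}$, which are smooth everywhere, are
$$\sigma_i=\theta_1\wedge dx_i+(1+h_1)\,dx_k\wedge dx_l,\tag{4-1-2}$$
where $(i,k,l)$ is a cyclic permutation of $(2,3,4)$. The product metric on $X_\ell$ has bounded geometry, and all its covariant derivatives of the forms $dx_j$ are bounded.

We return to the given configuration. Let $B\subset\mathbb R^4$ be a ball of radius 4, and let $\ell$ be a line nearest to its centre. By (4-1-1), the other lines contribute to $h_j$ and $F_j$ terms which are smooth on $B$ and are $O(D^{-1})$ in every $C^k$ norm. By the Poincaré lemma, their contribution to $F_j$ has a primitive on $B$ of the same size. Since $B\setminus\ell$ is simply connected, $X^0$ is isomorphic to $X_\ell$ over $B\setminus\ell$ in such a way that
$$h_j=h_j^\ell+O(D^{-1}),\qquad\theta_j=\theta_j^\ell+O(D^{-1}).\tag{4-1-3}$$
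Here $h_j^\ell,\theta_j^\ell$ belong to $X_\ell$, and the error terms are smooth and pulled back from $B$.

Near a line, two such isomorphisms differ by a gauge transformation which extends smoothly across the line. They therefore define a smooth 8-manifold $X\supset X^0$, with a $T$ action and a proper map $\pi:X\to\mathbb R^4$. The preimage of a line parallel to $\partial_j$ is a submanifold of codimension four on which $K_j$ vanishes.

For $j>m$ we have $h_j=0$ and $d\theta_j=0$. Thus $X=Y\times T^{4-m}$ for a manifold $Y$ of dimension $4+m$.

**Lemma 4-1-2.** *If there are $N\le\infty$ lines, then $Y$ is simply connected and $H_2(Y,\mathbb Z)$ is free of rank $N-m$.*

*Proof.* Let $Y^0\subset Y$ be the principal $T^m$ bundle over $W$. Its complement has codimension four, so $Y^0$ and $Y$ have the same $\pi_1$ and $\pi_2$. There is an exact sequence
$$0\to\pi_2(Y^0)\to H_2(W,\mathbb Z)\to\mathbb Z^m\to\pi_1(Y^0)\to0 .$$
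The middle map sends the sphere linking a line parallel to $\partial_j$ to the $j$th basis vector, up to sign. So it is onto, and the Hurewicz theorem completes the proof. ∎

### §4-2. A closed 4-form

Let $P_j$ be $dx_{1234}$ with the factor $dx_j$ replaced by $\theta_j$. Let $Q_j$ be $\theta_{1234}$ with the factor $\theta_j$ replaced by $dx_j$. We consider forms on $X^0$ of the shape
$$\sum_{i<j}b_{ij}\,dx_i\wedge\theta_i\wedge dx_j\wedge\theta_j+\sum_jc_jP_j-\sum_jQ_j .\tag{4-2-1}$$
In the formulas for $b_{ij}$ below, $\{k,l\}$ is the complement of $\{i,j\}$.

Given positive functions $V_1,\dots,V_4$, we substitute
$$p_j=\Big(\prod_{k\ne j}V_k\Big)^{1/2}dx_j,\qquad q_j=V_j^{-1/2}\theta_j$$
into (1-1). The result is the $\mathrm{Spin}(7)$ structure (4-2-1) with
$$b_{ij}=V_kV_l,\qquad c_j=V_1V_2V_3V_4.\tag{4-2-2}$$
For $V_j=1+h_j$ it is not closed. We define $\Psi$ by keeping only some of the terms. Namely, $\Psi$ is the form (4-2-1) with
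$$b_{ij}=1+h_k+h_l,\qquad c_j=1+\sum_kh_k+\sum_{\substack{k<l\\ k,l\ne j}}h_kh_l.\tag{4-2-3}$$
The two forms agree when at most one of the $h_j$ is non-zero. On $X_\ell$ both are the product $\mathrm{Spin}(7)$ structure, which we call $\Phi_\ell$.

**Proposition 4-2-1.** *The form $\Psi$ is closed, and it extends smoothly to $X$.*

*Proof.* We sort the terms of $d\Psi$ by their number of factors $\theta_j$. There is no term with three factors, because the $Q_j$ have constant coefficients. There is no term without a factor, because the base has dimension four. All our formulas are invariant under even permutations of the indices. So it suffices to examine the coefficients of $\theta_3\wedge\theta_4$ and of $\theta_1$.

We have $\partial_jh_j=0$ and
$$F_1\wedge dx_2=-\partial_2h_1\,dx_{234},\qquad dx_1\wedge F_2=\partial_1h_2\,dx_{134}.$$
The coefficient of $\theta_3\wedge\theta_4$ is therefore
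$$-\,d(h_1+h_2)\wedge dx_{34}+dx_1\wedge F_2-F_1\wedge dx_2=0 .$$
The coefficient of $\theta_1\wedge dx_{1234}$ is
$$-\partial_1c_1+b_{12}\,\partial_1h_2+b_{13}\,\partial_1h_3+b_{14}\,\partial_1h_4,$$
and this vanishes by (4-2-3). Hence $d\Psi=0$.

Consider a line parallel to $\partial_1$. Near its preimage, $h_2,h_3,h_4$ and $\theta_2,\theta_3,\theta_4$ are smooth. So are the forms $\sigma_i$ defined by (4-1-2), in view of (4-1-3). Put $s=h_2+h_3+h_4+h_2h_3+h_2h_4+h_3h_4$. Regrouping terms gives
$$\begin{aligned}\Psi={}&\tfrac12\sigma_2\wedge\sigma_2+s\,\sigma_2\wedge dx_{34}-dx_1\wedge\theta_{234}\\&+\sum dx_1\wedge\theta_i\wedge\big((1+h_k+h_l)\sigma_i+(h_i+h_kh_l)\,dx_{kl}\big)\\&-\sum\theta_{kl}\wedge\big(\sigma_i+h_i\,dx_{kl}\big),\end{aligned}\tag{4-2-4}$$
where the sums run over the cyclic permutations $(i,k,l)$ of $(2,3,4)$. Every term is smooth. The other directions follow by symmetry. ∎

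We next define a smooth $\mathrm{Spin}(7)$ structure close to $\Psi$. Fix a smooth function $\kappa$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $\Phi$ be given by (4-2-2) with
$$V_j=1+h_j\prod_{\ell_n\nparallel\,\partial_j}\kappa(r_n),$$
and let $g$ be its metric.

If $\ell_n$ is parallel to $\partial_1$, then on $\{r_n<1\}$ the form $\Phi$ is (4-2-4) with $h_2,h_3,h_4$ set equal to zero. This is the standard $\mathrm{Spin}(7)$ form built from the Gibbons-Hawking triple $\sigma_i$ and the 1-forms $dx_1,\theta_2,\theta_3,\theta_4$. Hence $\Phi$ is a $T$-invariant $\mathrm{Spin}(7)$ structure on all of $X$.

We measure the interaction between the lines by
$$\varepsilon=\sum_{n'<n,\ \ell_{n'}\nparallel\,\ell_n}u_{n'}u_n .$$

**Lemma 4-2-2.** *For large $D$ the following hold.*

1. *Under the identifications (4-1-3), both $\Phi$ and $\Psi$ differ from $\Phi_\ell$ by $O(D^{-1})$ in every $C^k$ norm. The structure $\Phi$ has bounded geometry, with uniform bounds.*
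2. *Balls of radius $R\ge1$ in $X$, and preimages of balls of radius $R\ge1$ in $\mathbb R^4$, have volume comparable to $R^4$.*
3. *We have $|\Psi-\Phi|\le C\varepsilon$ on $X$. Where all $r_n\ge1$, the derivatives of order $k$ of the coefficients of $\Psi-\Phi$ are bounded by $C_k\varepsilon$.*

*Proof.* The estimate in (1) follows from (4-1-3). We use (4-2-4) within distance 1 of $\ell$, and (4-2-1) elsewhere. Since $V_j\ge1$, the proper map $\pi$ does not increase distances, so $g$ is complete. The remaining bounds are inherited from $X_\ell$.

By (1), the preimage of a unit ball of $\mathbb R^4$ has bounded diameter, and its volume is bounded above and below. Together with the Lipschitz property of $\pi$ and the bounded geometry, this gives (2).

For (3), note that where all $r_n\ge1$ we have
$$h_j\le\sum_{\ell_n\parallel\,\partial_j}u_n\le C,\qquad|\partial^kh_j|\le C_kh_j .$$
Where all $r_n\ge2$, every monomial in the difference of (4-2-2) and (4-2-3) contains a product $h_ih_j$ with $i\ne j$, and $h_ih_j\le\varepsilon$. Suppose instead that $r_n\le2$ for a line parallel to $\partial_1$. Then every term of $\Psi-\Phi$ contains a factor $h_i$ with $i\ne1$, and $h_i\le3\varepsilon$ because $u_n\ge1/3$. The other factors are bounded, by (4-2-4) for $r_n\le1$, and with all their derivatives for $1\le r_n\le2$. ∎

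### §4-3. The primary correction

The function $\varepsilon$ is not square integrable, but it satisfies the following estimates.

**Lemma 4-3-1.** *With norms taken on $\mathbb R^4$,*
$$\|\varepsilon\|_{L^3}+\|\varepsilon\|_{L^\infty}+\sum_n\|u_n^{1/4}\varepsilon\|_{L^2}\le CD^{-1/16}.$$

*Proof.* For $n'<n$ we have $u_{n'}u_n\le(r_{n'}+r_n)^{-1}\le(2^nD)^{-1}$. Summing gives $\varepsilon\le C/D$. Suppose that the two lines are not parallel. Lemma 2-2 with $(\lambda,\mu)=(5/2,0)$ gives
$$\int(u_{n'}u_n)^3\le C(2^nD)^{-1/2},$$
and hence $\|\varepsilon\|_{L^3}\le CD^{-1/6}$.

Let $n''$ be any index, and put $M=\max(n,n'')$. Then $u_{n'}u_nu_{n''}\le(2^MD)^{-1}$. Lemma 2-2 with $(\lambda,\mu)=(15/8,3/8)$ gives
$$\int u_{n'}^2u_n^2u_{n''}^{1/2}\le C(2^MD)^{-1/8}.$$
At most $3M^2$ triples have a given $M$. So the last sum in the lemma is at most $C\sum_MM^2(2^MD)^{-1/16}$. ∎

**Theorem 4-3-2.** *There is a constant $D_0$ with the following property. For every $D$-sparse configuration with $D\ge D_0$, the manifold $X$ carries a $T$-invariant closed $\mathrm{Spin}(7)$ structure*
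$$\Phi'=\rho_{\exp a}\Phi,\qquad\|a\|_{(4)}\le CD^{-1/16}.$$
*Its metric $g'$ is complete and Ricci-flat, with bounded curvature. Balls of radius $R\ge1$ have volume comparable to $R^4$.*

*Proof.* We identify $T$-invariant forms on $X^0$ with functions $W\to E^*$. Put
$$\chi=\prod_n\kappa(r_n),\qquad U_1=\sum_nu_n,\qquad U_2=\sum_nu_n^2 .$$
The functions $U_1$ and $U_2$ are bounded by (4-1-1). By lemmas 4-2-2 and 4-3-1, we can apply lemma 2-3 to $w=\chi(\Psi-\Phi)$, extended by zero. Let $\beta$ be the resulting 3-form, and set
$$e=\Psi-\Phi+d(\chi\beta).$$
This is a smooth $T$-invariant form on $X$, and $\Phi+e$ is closed by proposition 4-2-1.

Since $|d\chi|+\chi|F_j|\le CU_2$, we have
$$d(\chi\beta)=\chi\,d_0\beta+d\chi\wedge\beta+\chi\sum_jF_j\wedge i_{K_j}\beta=\chi\,d_0\beta+O(U_2|\beta|).$$
Therefore
$$|e|\le C\big(\varepsilon+|\partial\beta|+U_2|\beta|\big).\tag{4-3-1}$$

We claim that the self-dual part for $g$ satisfies the better estimate
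$$|e_+|\le C\big(U_1\varepsilon+U_1|\partial\beta|+U_2|\beta|\big).\tag{4-3-2}$$
Where some $r_n\le2$ we have $U_1\ge1/3$, so this follows from (4-3-1). Elsewhere
$$e=w+d_0\beta+O(U_2|\beta|).$$
There $w+d_0\beta$ is anti-self-dual for $g_0$, and the Hodge stars of $g$ and $g_0$ differ by $O(U_1)$. This proves the claim.

The volume form of $g$ has density $V_1V_2V_3V_4$ with respect to that of $g_0$. This density is bounded outside the tubes $\{r_n<1\}$, and its integral over any unit ball is bounded. Inside the tubes $\beta$ does not contribute to $e$, while $\varepsilon$ and $U_1$ vary by bounded factors on unit balls. Hence the norms of $e$ and $e_+$ on $X$ are bounded by the norms on $\mathbb R^4$ of the right hand sides of (4-3-1) and (4-3-2).

By (2-2) and lemma 4-3-1,
$$\|e_+\|_{L^2}\le C\sum_n\big(\|u_n\varepsilon\|_{L^2}+\|u_n\partial\beta\|_{L^2}+\|u_n^2\beta\|_{L^2}\big)\le CD^{-1/16}.$$
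The function $U_2|\beta|$ is $O(D^{-1/16})$ both in $L^2$ and in $L^\infty$, hence in $L^4$. By interpolation and (2-1), so are $\varepsilon$ and $\partial\beta$ in $L^4$. Thus $\|e\|_{L^4}\le CD^{-1/16}$. Finally, lemma 4-2-2 (1) and (2-1) give $\|e\|_{C^2}\le CD^{-1/16}$.

The bounds on the geometry of $\Phi$ are uniform, so theorem 1-2 applies when $D$ is large. The metric $g'$ is uniformly equivalent to $g$, and $a$ has bounded derivatives. The remaining assertions follow from (S3) and lemma 4-2-2. ∎

## §5. Parallel forms

In this section $\nabla$ is the Levi-Civita connection of $g'$. By lemma 4-2-2 and theorem 4-3-2, the metric $g'$ is within $O(D^{-1/16})$ of the local models $X_\ell$ in the $C^1$ norm. We enlarge $D_0$ when necessary.

We shall use the following consequence of Cartan's formula, which also underlies the multi-moment maps of [18], [19].

$(*)$ *If commuting vector fields $Z_1,\dots,Z_p$ preserve a closed $p$-form $\alpha$, then the function $\alpha(Z_1,\dots,Z_p)$ is constant. It is zero if one of the fields has a zero.*

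**Lemma 5-1.** *Every parallel form on $X$ is $T$-invariant.*

*Proof.* The circle generated by $K_j$ acts on the finite dimensional space of complex parallel forms. Let $\alpha\ne0$ satisfy $L_{K_j}\alpha=i\nu\alpha$ with $\nu\in\mathbb Z$. Since $\alpha$ is parallel, $|\nu|\le C|\nabla K_j|$ at every point. Take a point with $r_1=D$. Its distance from every line is at least $D$, so comparison with the model gives $|\nabla K_j|=O(D^{-1/16})$ there. Hence $\nu=0$. ∎

**Lemma 5-2.** *For $j>m$ the vector field $K_j$ is parallel.*

*Proof.* The 1-form dual to $K_j$ for $g$ is the closed form $\theta_j$. The dual for $g'$ is therefore $\theta_j+\gamma$, with $|\gamma|\le C|a|$. In particular $\gamma\in L^4$. Since $K_j$ is a Killing field of a Ricci-flat metric, $d^*d\gamma=0$.

Let $\zeta=1-\kappa(|x|/R)$. Pairing $d^*d\gamma$ with $\zeta^2\gamma$ and using lemma 4-2-2 (2), we obtain
$$\int\zeta^2|d\gamma|^2\le4\int|d\zeta|^2|\gamma|^2\le CR^{-2}(R^4)^{1/2}\Big(\int_{|x|\ge R}|\gamma|^4\Big)^{1/2}.$$
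The right hand side tends to zero as $R\to\infty$. So $d\gamma=0$. A Killing field whose dual form is closed is parallel. ∎

**Proposition 5-3.** *The parallel vector fields on $X$ are exactly the constant linear combinations of the $K_j$ with $j>m$.*

*Proof.* Let $Z$ be parallel. It preserves $\Phi'$, and it commutes with the $K_j$ by lemma 5-1. Consider the four 1-forms
$$\Phi'(K_i,K_k,K_l,\,\cdot\,),\qquad i<k<l .$$
Each triple contains $K_1$ or $K_2$, and these fields have zeros because $m\ge2$. By $(*)$, the four forms vanish on $Z$ and on every $K_j$.

With $\Phi$ in place of $\Phi'$ these forms are $\pm dx_1,\dots,\pm dx_4$. So they are linearly independent on an open set far from the lines. On this set $Z=\sum_jz_jK_j$, with $T$-invariant functions $z_j$. The Killing equation for $Z$, evaluated on $K_i$ and an arbitrary vector, gives
$$\sum_jg'(K_i,K_j)\,dz_j=0\qquad(i=1,\dots,4).$$
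Thus the $z_j$ are locally constant. A Killing field is determined by its restriction to an open set, so $Z=\sum_jz_jK_j$ on $X$ with constant $z_j$.

By lemma 5-2 we may assume that $z_j=0$ for $j>m$. Suppose that $Z\ne0$, and normalize so that $z_j=\max_i|z_i|=1$ for some $j\le m$. Take a point over a line $\ell$ parallel to $\partial_j$. In the model $X_\ell$, the fields $K_i$ with $i\ne j$ are parallel, while $\nabla K_j$ at this point generates a non-trivial rotation of period $2\pi$. Since $g'$ is $C^1$ close to the model, $\nabla Z\ne0$. This is a contradiction. ∎

## §6. Calabi-Yau and $G_2$ structures

**Theorem 6-1.** *Let $D\ge D_0$, and consider a $D$-sparse configuration of $N\le\infty$ lines in $m=2$ or $m=3$ directions. Then $Y$ carries a complete metric with holonomy $\mathrm{SU}(3)$ if $m=2$, and with holonomy $G_2$ if $m=3$. It has properties (2), (3) and (4) of the main theorem, with $b=N-m$.*

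*Proof.* Give $Y=X/T^{4-m}$ the quotient metric of $g'$. By lemma 5-2 the torus $T^{4-m}$ is generated by parallel vector fields. So $X$ is locally the Riemannian product of $Y$ and a flat factor, and the fibres of $X\to Y$ are mutually isometric flat tori. Completeness, the curvature bound and the volume growth therefore pass from $X$ to $Y$.

By lemma 4-1-2, $Y$ is simply connected and $H_2(Y,\mathbb Z)$ is free of rank $N-m$. The holonomy group of $Y$ is thus the restricted holonomy group of $X$.

A parallel vector field on $Y$ lifts to a parallel vector field on $X$ orthogonal to the $K_j$ with $j>m$. It vanishes by proposition 5-3. Hence the restricted holonomy group of $X$ has a fixed subspace of dimension exactly $4-m$. By (S4) this group is $\mathrm{SU}(3)$ for $m=2$ and $G_2$ for $m=3$.

The forms defining the structure on $Y$ are obtained from $\Phi'$ by contraction with the parallel vector fields. So they are preserved by the remaining torus $T^m$, which acts freely on $Y^0$. ∎

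## §7. Spin(7) structures

**Theorem 7-1.** *Let $D\ge D_0$, and consider a $D$-sparse configuration of $N\le\infty$ lines in all four directions. Then the metric $g'$ on $Y=X$ is complete and has holonomy $\mathrm{Spin}(7)$. It has properties (2), (3) and (4) of the main theorem, with $b=N-4$.*

*Proof.* By lemma 4-1-2 and theorem 4-3-2, only the holonomy group remains to be determined. The manifold $X$ is simply connected, and it has no non-zero parallel vector field by proposition 5-3. By (S4), the holonomy group is either $\mathrm{Spin}(7)$ or a subgroup of $\mathrm{SU}(4)$.

In the second case there are a parallel Kähler form $\omega$ and a non-zero parallel $(4,0)$ form $\Omega$. Both are $T$-invariant by lemma 5-1. Every $K_j$ has a zero, so $(*)$ gives
$$\omega(K_i,K_j)=0,\qquad\Omega(K_1,K_2,K_3,K_4)=0 .$$
The first equation says that the free orbits are Lagrangian. But a non-zero $(4,0)$ form does not vanish on a Lagrangian subspace, and this contradicts the second equation. ∎

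The main theorem follows by taking $N=b+m$ lines, with $m=2,3,4$ respectively. In particular, an infinite configuration in three directions gives a complete $G_2$ manifold of infinite topological type, and one in four directions gives such a $\mathrm{Spin}(7)$ manifold.
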